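\documentclass[12pt,reqno]{amsart}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\Ch}{\mathrm{Ch}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\PSL}{\mathrm{PSL}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\im}{im}

\title{On the K\"unneth formula for Chow rings of classifying spaces}
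\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the product map $\CH^*BG\otimes \CH^*BG\to \CH^*B(G\times G)$ for a complex linear algebraic group $G$. We show that surjectivity of this map modulo a prime $\ell$ is inherited by centralizers of elementary abelian $\ell$-subgroups. For a finite group, surjectivity forces the $\ell$-part of the Bogomolov multiplier to vanish. It follows that the K\"unneth formula for a product of two classifying spaces fails over $\CC$ at every prime. It fails for $\PGL_n$ when $n$ is not cube-free, and for every finite simple classical group of dimension at least $50$. This disproves Totaro's conjecture that finite simple groups are mixed Tate. It also shows that the Chow ring of a split connected reductive group can depend on the base field and need not be finitely generated.
\end{abstract}

\maketitle

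\section{Introduction}

Let $G$ be a linear algebraic group over $\CC$, for instance a finite group. Totaro \cite{Tot99} defined the Chow ring $\CH^*BG$ by approximating $BG$ with smooth varieties. Given a second group $H$, there is an external product
\begin{equation}\label{eq:kunneth}
\CH^*BG\otimes_{\ZZ}\CH^*BH\longrightarrow \CH^*B(G\times H).
\end{equation}
Chow groups of varieties rarely obey a K\"unneth formula. Totaro proved that \eqref{eq:kunneth} is nevertheless an isomorphism for many groups, and raised the question whether it always is; see \cite{Tot99,Tot14}.

The closest earlier work is \cite{Tot16}. There Totaro showed that a stronger formula, in which $BH$ is replaced by an arbitrary smooth variety, fails for finite groups with nontrivial unramified cohomology. The stronger formula holds when the motive of $BG$ is mixed Tate. He proved that this is the case for the symmetric groups, and for $\GL_n(\FF_q)$ at primes not dividing $q$, and conjectured that it is the case for all finite simple groups. The usual obstruction cannot be applied to these groups, since their Bogomolov multipliers vanish \cite{Kun10}. To our knowledge, three problems have remained open: this conjecture, the analogous question for connected groups, and the original question about \eqref{eq:kunneth}.

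We give a negative answer to all three. We prove that \eqref{eq:kunneth} is not surjective modulo $\ell$ when $H=G$ and $G$ is any of the following.
\begin{enumerate}
\item A finite group whose Bogomolov multiplier has $\ell$-torsion (Theorem \ref{thm:finite}). There are such groups of order $\ell^5$ for odd $\ell$, and of order $64$ for $\ell=2$.
\item The group $\PGL_n(\CC)$ with $\ell^3\mid n$, or the group $\PSL_n(\FF_q)$ with $\ell^3\mid\gcd(n,q-1)$ (Theorem \ref{thm:pgl}).
\item A finite simple classical group in characteristic $\ell$ whose natural module has dimension at least $50$, or at least $16$ in the linear case (Theorem \ref{thm:classical}).
\end{enumerate}
None of these groups is mixed Tate, and each has a Chow ring that is not finitely generated over some extension field of $\CC$. This is Theorem \ref{thm:tate}.

Our argument shares some themes with the work of Okay and Williams \cite{OW20} on the classifying space for commutativity. They study that space at a prime $\ell$ by decomposing it over the abelian subgroups of $G$ and replacing tori by their $\ell$-power torsion. This leads to the Borel constructions
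\[
EG\times_G\Hom(\pi,G)\simeq\coprod_{\langle\rho\rangle}BZ_G(\rho)
\]
for finite abelian $\ell$-groups $\pi$. By a theorem of Dwyer and Zabrodsky \cite{DZ87}, these are determined modulo $\ell$ by $BG$. Thus a mod-$\ell$ property of $BG$ can be expected to constrain the centralizers of commuting tuples, and an obstruction that vanishes on $G$ may be visible on one of them.

The K\"unneth formula behaves in this way. Theorem \ref{thm:centralizer} shows that the formula descends to centralizers. In $\PGL_n(\CC)$ we find a centralizer that is an extension of a finite group by a torus, and we show that the torus can be replaced by a finite torsion subgroup. For a finite group, the K\"unneth formula gives a decomposition of the diagonal in Morava $K$-theory. A decomposition over the abelian subgroups then shows that the Bogomolov multiplier has no $\ell$-torsion.

The method does not decide whether $\CH^*BG$ is finitely generated over $\CC$ itself. Nor does it decide whether $BG$ is stably rational for $\PGL_n$ or for finite simple groups. Indeed, Example \ref{ex:rational} shows that rationality does not imply the K\"unneth formula.

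\section{Preliminaries}

\subsection{Chow rings of classifying spaces}
We fix a prime $\ell$ and write $\Ch^*$ for $\CH^*\otimes\ZZ/\ell$. Groups are linear algebraic groups over $\CC$, and a finite group is regarded as one of dimension $0$. The centralizer of $A$ in $G$ is denoted by $Z_G(A)$.

An \emph{approximation} to $BG$ is a smooth quasi-projective quotient $X=U/G$, where $U$ is a nonempty open subset of a representation and $G$ acts freely on $U$. The codimension $c$ of the complement of $U$ can be made arbitrarily large. The map $\Ch^iBG\to\Ch^iX$ is surjective for all $i$ and bijective for $i<c$, and the same holds over every extension of $\CC$. The connectivity of the classifying map $X(\CC)\to BG$ tends to infinity with $c$. We use the equivariant Chow rings $\Ch^*_G(Y)$ of smooth $G$-varieties $Y$, for which we refer to \cite{EG98,Tot14}.

\subsection{The cokernel of the product map}

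\begin{defn}
For groups $G$ and $H$ we put
\[
Q(G,H)=\coker\bigl(\Ch^*BG\otimes\Ch^*BH\to\Ch^*B(G\times H)\bigr).
\]
We say that $G$ is \emph{K\"unneth at $\ell$} if $Q(G,G)=0$.
\end{defn}

Clearly $Q(G,H)\cong Q(H,G)$, and this group vanishes if \eqref{eq:kunneth} is surjective. Now fix $H$. For a smooth $G$-variety $Y$, on which $H$ acts trivially, set
\[
Q_G(Y)=\coker\bigl(\Ch^*_G(Y)\otimes\Ch^*BH\to\Ch^*_{G\times H}(Y)\bigr).
\]
This is a module over $\Ch^*_G(Y)$, and it is contravariant in the pair $(G,Y)$.

\begin{lem}\label{lem:formal}
The groups $Q_G(Y)$ have the following properties.
\begin{enumerate}
\item If $G_1$ and $G_2$ are closed subgroups of $L$, then $Q_{G_1}(L/G_2)\cong Q_{G_2}(L/G_1)$. In particular $Q_G(G/G')\cong Q(G',H)$ for a closed subgroup $G'\subset G$.
\item Restriction to an invariant open subset is surjective.
\item If $\mathcal E$ is an equivariant vector bundle of rank $r$ on $Y$, then $Q_G(\PP(\mathcal E))\cong Q_G(Y)^{\oplus r}$.
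\item An equivariant closed embedding $i\colon Y'\to Y$ of smooth varieties induces a map $i_*\colon Q_G(Y')\to Q_G(Y)$. The composite $i^*i_*$ is multiplication by the top Chern class of the normal bundle.
\item If $\mu_\ell$ acts trivially on $Y$, then $Q_{G\times\mu_\ell}(Y)=Q_G(Y)[x]$, where $x$ is the first Chern class of the standard character of $\mu_\ell$.
\item Let $L$ be a product of general linear groups, with diagonal torus $T$ and Weyl group $W$. If $G\subset L$ is closed, then $Q_T(L/G)\cong Q(G,H)^{\oplus|W|}$.
\end{enumerate}
\end{lem}

\begin{proof}
The analogues of (1)--(5) for equivariant Chow rings are standard. For (1), both sides are computed from the action of $G_1\times G_2$ on $L$. For (5), one has $\CH^*_{G\times\mu_\ell}(Y)=\CH^*_G(Y)[x]/(\ell x)$. In each case the formulas for $G$ and for $G\times H$ are compatible with the external product, so they pass to the cokernel.

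For (6), part (1) gives $Q_T(L/G)\cong Q_G(L/T)$. If $B\supset T$ is a Borel subgroup, then $L/T\to L/B$ is an equivariant tower of affine bundles, so it induces isomorphisms on Chow rings. The variety $L/B$ is an equivariant tower of projective bundles over a point, and we apply (3).
\end{proof}

\subsection{The Bogomolov multiplier}
Let $G$ be finite. The \emph{Bogomolov multiplier} $B_0(G)$ is the subgroup of $H^3(BG;\ZZ)\cong H^2(G;\CC^\times)$ consisting of the classes that vanish on every abelian subgroup \cite{Bog87}. We detect it by a well-known criterion.

\begin{lem}\label{lem:criterion}
Let $Z$ be a central subgroup of a finite group $\tilde G$. Let $Z_0$ be the subgroup generated by those commutators $[a,b]$ that lie in $Z$. If $\ell$ divides the index of $Z_0$ in $Z\cap[\tilde G,\tilde G]$, then $B_0(\tilde G/Z)$ has an element of order $\ell$.
\end{lem}

\begin{proof}
The kernel of the transgression $\Hom(Z,\CC^\times)\to H^2(\tilde G/Z;\CC^\times)$ consists of the characters that extend to $\tilde G$. These are the characters trivial on $Z\cap[\tilde G,\tilde G]$. The same description applies to the preimage $\tilde A$ of an abelian subgroup of $\tilde G/Z$, and $[\tilde A,\tilde A]\subset Z_0$. Hence the characters trivial on $Z_0$ transgress into $B_0(\tilde G/Z)$. Their image is dual to $(Z\cap[\tilde G,\tilde G])/Z_0$.
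\end{proof}

\section{The K\"unneth formula and centralizers}

In this section we show that the property of being K\"unneth at $\ell$ passes to three kinds of subgroup. Centralizers are the main case. As in \cite{Qui71} and \cite{OW20}, we work with a faithful representation and its maximal tori. The argument with Euler classes is modelled on Duflot's \cite{Duf83}. A related result is Hemminger's computation of Lannes's $T$-functor on Chow rings \cite{Hem21}, which we do not need.

\subsection{Centralizers}

\begin{thm}\label{thm:centralizer}
Let $A$ be an elementary abelian $\ell$-subgroup of $G$, and let $H$ be any group. Then $Q(Z_G(A),H)$ embeds in a finite direct sum of copies of $Q(G,H)$.
\end{thm}

\begin{proof}
By induction on the rank of $A$, we may assume that $A=\langle g\rangle\cong\mu_\ell$. Choose an embedding $G\subset\GL_n$ such that $g$ lies in the diagonal torus $T$. The group $L=Z_{\GL_n}(g)$ is a product of general linear groups containing $T$. Put
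\[
Y=\GL_n/G,\qquad Y'=L/Z_G(g).
\]
Then $Y'$ is the $L$-orbit of the base point of $Y$, and it lies in the fixed locus $Y^g$.

The fixed locus is smooth. For $y\in Y^g$, the derivative $\mathfrak{gl}_n\to T_yY$ of the orbit map is surjective and $A$-equivariant. On taking invariants we find that $\operatorname{Lie}(L)\to T_y(Y^g)$ is surjective. So every $L$-orbit in $Y^g$ is open, and $Y'$ is a connected component of $Y^g$. The inclusion $i\colon Y'\to Y$ is therefore a closed embedding. Its normal bundle splits $T$-equivariantly as
\[
N=N_1\oplus\dots\oplus N_{\ell-1},
\]
where $A$ acts on $N_j$ by the $j$-th power of the standard character. By Lemma \ref{lem:formal}(6), it is enough to show that $i_*\colon Q_T(Y')\to Q_T(Y)$ is injective. By Lemma \ref{lem:formal}(4), this follows if the top Chern class $e$ of $N$ acts injectively on $Q_T(Y')$.

The group $A$ acts trivially on $Y'$. Hence the multiplication $m\colon T\times A\to T$ induces a map
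\[
m^*\colon Q_T(Y')\to Q_{T\times A}(Y')=Q_T(Y')[x].
\]
It is injective, because restriction to $T$ is a left inverse, and it satisfies $m^*(ey)=m^*(e)\,m^*(y)$. If $N_j$ has rank $r_j$, then
\[
m^*(e)=\prod_{j=1}^{\ell-1}\Bigl((jx)^{r_j}+c_1(N_j)(jx)^{r_j-1}+\dots+c_{r_j}(N_j)\Bigr).
\]
The leading coefficient of this polynomial in $x$ is a unit of $\FF_\ell$. So $m^*(e)$ acts injectively on $Q_T(Y')[x]$, and $ey=0$ implies $y=0$.
\end{proof}

\subsection{Retracts and open orbits}
The third case of the next result is what will let us replace a torus by a torsion subgroup.

\begin{cor}\label{cor:descent}
Suppose that $G$ is K\"unneth at $\ell$. A closed subgroup $G'\subset G$ is K\"unneth at $\ell$ in each of the following cases.
\begin{enumerate}
\item $G'$ is the centralizer of an elementary abelian $\ell$-subgroup.
\item $G'$ is a retract of $G$.
\item $G'$ is the stabilizer of a point with open orbit in $\PP(V)$, for some representation $V$ of $G$.
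\end{enumerate}
\end{cor}

\begin{proof}
We claim that $Q(G,H)=0$ implies $Q(G',H)=0$, for every $H$. In case (1) this is Theorem \ref{thm:centralizer}. In case (2) the group $Q(G',H)$ is a summand of $Q(G,H)$. In case (3), parts (1)--(3) of Lemma \ref{lem:formal} give a surjection
\[
Q(G,H)^{\oplus\dim V}\cong Q_G(\PP(V))\longrightarrow Q_G(G/G')\cong Q(G',H).
\]
Taking $H=G$ in the claim gives $Q(G,G')\cong Q(G',G)=0$. Taking $H=G'$ then gives $Q(G',G')=0$.
\end{proof}

\section{The K\"unneth formula for finite groups}

Throughout this section $G$ is finite. We obtain an obstruction to the K\"unneth formula in two steps. The first passes from Chow rings to Morava $K$-theory, and the second from Morava $K$-theory to the Bogomolov multiplier.

\subsection{The diagonal}
Let $K(h)$ be Morava $K$-theory of height $h\geq1$ at $\ell$. Its coefficient ring is a graded field of characteristic $\ell$, concentrated in even degrees. Let
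\[
\delta\in MU^0(BG\times BG)
\]
be the transfer of $1$ from the diagonal subgroup of $G\times G$. Strickland \cite{Str00} proved that the diagonal transfer makes $\Sigma^\infty BG_+$ self-dual in the $K(h)$-local category. In particular, the slant product
\begin{equation}\label{eq:duality}
K(h)_j(BG)\to K(h)^{-j}(BG),\qquad y\mapsto\delta/y,
\end{equation}
is an isomorphism.

We also use the algebraic cobordism $\Omega^*$ of Levine and Morel \cite{LM07}. For a smooth quasi-projective variety $X$, this is a graded algebra over the Lazard ring $\LL=\ZZ\oplus\LL^{<0}$. It vanishes in degrees above $\dim X$, and $\Omega^*(X)\otimes_\LL\ZZ=\CH^*X$. There is a ring map $\Omega^*(X)\to MU^{2*}(X(\CC))$ that commutes with pullbacks and projective pushforwards.

The next argument is an analogue for $BG$ of the classical use of a decomposed diagonal on a smooth projective variety, as in \cite{ES93}.

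\begin{pro}\label{pro:even}
If $G$ is K\"unneth at $\ell$, then $K(h)^*(BG)$ is concentrated in even degrees for every $h\geq1$.
\end{pro}

\begin{proof}
Let $X=U/G$ be an approximation to $BG$. Then $X\times X$ is an approximation to $B(G\times G)$, so $\Ch^*X\otimes\Ch^*X\to\Ch^*(X\times X)$ is surjective. Hence the graded $\LL$-module
\[
M=\coker\bigl(\Omega^*X\otimes_\LL\Omega^*X\to\Omega^*(X\times X)\bigr)\otimes\ZZ/\ell
\]
satisfies $M=\LL^{<0}M$. As $M$ is bounded above in degree, it is zero.

The finite \'etale map $(U\times U)/G\to X\times X$ defines a class in $\Omega^0(X\times X)$. Its image in complex cobordism is the restriction $\delta_X$ of $\delta$. Since $M=0$, we can write
\[
\delta_X=\sum_i a_i\times b_i+\ell c,\qquad a_i,b_i\in MU^{\mathrm{even}}(X(\CC)).
\]

Let $y\in K(h)_j(BG)$ with $j$ odd. It is supported on a finite subcomplex, so it lifts to some $y'\in K(h)_j(X(\CC))$ whenever $X(\CC)\to BG$ is sufficiently connected. The restriction of $\delta/y$ to $X(\CC)$ is then
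\[
\delta_X/y'=\sum_i a_i\,\langle b_i,y'\rangle+\ell\,(c/y')=0,
\]
because each $\langle b_i,y'\rangle$ is a coefficient of odd degree. Thus $\delta/y$ vanishes on every finite subcomplex of $BG$. Since $K(h)^*(BG)$ is the dual of $K(h)_*(BG)$, we have $\delta/y=0$. The isomorphism \eqref{eq:duality} is therefore zero in odd degrees.
\end{proof}

\begin{rem}
For odd $\ell$, Kriz and Lee \cite{Kri97,KL00} showed that the Sylow $\ell$-subgroup of $\GL_4(\FF_\ell)$ has nonzero odd $K(2)$-cohomology. By Proposition \ref{pro:even}, this group is not K\"unneth at $\ell$. For the groups in Section \ref{sec:calc} we need an obstruction that can be read off from commutators.
\end{rem}

\subsection{Classes that vanish on abelian subgroups}
Let $E$ be the Lubin--Tate spectrum of height $2$ over $\bar\FF_\ell$. It is even periodic, and $E^0=W(\bar\FF_\ell)[[u_1]]$. For a space $Y$ we write $E^Y$ for the function spectrum $F(Y_+,E)$. Put $\cK=K(\ZZ/\ell,2)$, and let $C_\ell$ be a cyclic group of order $\ell$ with generator $u$. We use the following facts.
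\begin{enumerate}
\item[(E1)] If $K(2)^*(BG)$ is concentrated in even degrees, then $E^*(BG)$ is a finitely generated free $E^*$-module on generators of even degree \cite{Rav82}, \cite[Proposition 8.4]{HS99}.
\item[(E2)] There is an equivalence of commutative $E$-algebras $E^{\cK}\simeq E[C_\ell]$. Under it, restriction to the base point is the augmentation $E[C_\ell]\to E$. This is due to Hopkins and Lurie \cite[Corollary 5.3.26]{HL13}; see \cite[Theorem 1.1]{BCSY24}. The assertion about the base point is naturality for the homomorphism $C_\ell\to 1$.
\item[(E3)] Suppose that $Y_1$ and $Y_2$ are spaces over $\cK$ and that $Y_1$ is $\pi$-finite. Then the natural map $E^{Y_1}\otimes_{E^{\cK}}E^{Y_2}\to E^{Y_1\times_{\cK}Y_2}$ is an equivalence \cite[Theorem B(2)]{BCSY24}. Here the fibre product is a homotopy pullback and the tensor product is $T(2)$-localized.
\end{enumerate}
We regard $u$ as an element of $E^0(\cK)$, and we identify a class $a\in H^2(BG;\ZZ/\ell)$ with a pointed map $a\colon BG\to\cK$. Let $\beta a\in H^3(BG;\ZZ)$ be its integral Bockstein.

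\begin{lem}\label{lem:trivial}
Suppose that $E^0(BG)$ is torsion-free and that $\beta a\in B_0(G)$. Then $a^*u=1$.
\end{lem}

\begin{proof}
Let $v\in E^0(\CC P^\infty)$ be the pullback of $u$ along the reduction map $K(\ZZ,2)\to\cK$. It is a power series with constant term $1$, and
\[
(v-1)(1+v+\dots+v^{\ell-1})=0.
\]
The second factor has constant term $\ell$, and $E^0(\CC P^\infty)$ is a domain. So $v=1$. If $A\subset G$ is abelian, then $\beta a$ vanishes on $BA$, so the restriction of $a$ to $BA$ factors through $K(\ZZ,2)$. Hence $\xi=a^*u-1$ vanishes on $BA$.

We next show that $\xi$ is nilpotent, by the method of \cite{Qui71,HKR00}. Embed $G$ in $U(n)$ and let $F$ be the manifold of complete flags in $\CC^n$. The isotropy groups of $F$ are the intersections of $G$ with maximal tori of $U(n)$, so they are abelian. Cover $F$ by tubular neighbourhoods of finitely many orbits, say $k$ of them. The class $\xi$ vanishes on the Borel construction of each neighbourhood, so $\xi^k$ vanishes on $EG\times_GF$. The projective bundle theorem shows that $E^*(BG)\to E^*(EG\times_GF)$ is injective. Thus $\xi^k=0$.

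Finally, the relation $(1+\xi)^\ell=1$ has the form $\ell\xi=\xi^2w$ with $w\in E^0(BG)$. It gives $\ell^k\xi=\xi^{k+1}w^k=0$, and so $\xi=0$.
\end{proof}

\begin{lem}\label{lem:nontrivial}
Suppose that $E^*(BG)$ is torsion-free and concentrated in even degrees. If $a^*u=1$, then $\beta a=0$.
\end{lem}

\begin{proof}
By (E2), the map $a$ makes $E^{BG}$ an $E$-module with an action of $C_\ell$. The generator acts on homotopy groups as multiplication by $a^*u$, that is, trivially. The spectrum of $E^{\cK}$-module maps $E\to E^{BG}$ is $(E^{BG})^{hC_\ell}$. In its homotopy fixed point spectral sequence, the group $H^s(C_\ell;\pi_tE^{BG})$ vanishes unless $s$ and $t$ are both even. All differentials are therefore zero, and there is an $E^{\cK}$-module map $E\to E^{BG}$ sending $1$ to $1$. Its composite with the restriction $E^{BG}\to E$ to the base point is an equivalence. So this restriction has a section as a map of $E^{\cK}$-modules.

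Form the homotopy pullbacks
\[
\hat B=BG\times_{\cK}K(\ZZ,2),\qquad \Phi=\ast\times_{\cK}K(\ZZ,2)\simeq\CC P^\infty .
\]
Tensoring the section with $E^{K(\ZZ,2)}$ over $E^{\cK}$ and applying (E3), we see that $E^*(\hat B)\to E^*(\Phi)$ is surjective. Let $j\colon S^2\to\Phi\to\hat B$ be the inclusion of the bottom cell. There is then a class $\theta\in\tilde E^2(\hat B)$ with
\begin{equation}\label{eq:unit}
j^*\theta=1\in\tilde E^2(S^2)=E^0.
\end{equation}

The sequence $\Phi\to\hat B\to BG$ is the principal fibration classified by $\beta a$. Suppose that $\beta a\neq0$, so that it has order $\ell$. By the Serre spectral sequence, the image of $H^2(\hat B;\ZZ)$ in $H^2(\Phi;\ZZ)=\ZZ$ is $\ell\ZZ$. Thus every homomorphism $H_2(\hat B;\ZZ)\to\ZZ$ sends $j_*[S^2]$ to a multiple of $\ell$. The group $H_2(\hat B;\ZZ)$ is finitely generated, so $j_*[S^2]$ is divisible by $\ell$ modulo torsion.

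Since $\hat B$ is connected, the Hurewicz map $\pi_2(\Sigma^\infty\hat B)\to H_2(\hat B;\ZZ)$ is surjective. Its kernel is a quotient of $H_1(\hat B;\ZZ/2)$, and so is finite. Hence the stable class of $j$ is also divisible by $\ell$ modulo torsion. Now $f\mapsto f^*\theta$ is a homomorphism from $\pi_2(\Sigma^\infty\hat B)$ to the torsion-free group $E^0$. It follows that $j^*\theta\in\ell E^0$, which contradicts \eqref{eq:unit}.
\end{proof}

The obstruction we were seeking follows at once.

\begin{thm}\label{thm:finite}
Let $G$ be a finite group such that $B_0(G)$ has an element of order $\ell$. Then $G$ is not K\"unneth at $\ell$. In particular,
\[
\CH^*BG\otimes\CH^*BG\to\CH^*B(G\times G)
\]
is not surjective.
\end{thm}

\begin{proof}
An element of order $\ell$ in $B_0(G)$ can be written as $\beta a$. Suppose that $G$ is K\"unneth at $\ell$. By Proposition \ref{pro:even} and (E1), the module $E^*(BG)$ is torsion-free and concentrated in even degrees. Lemma \ref{lem:trivial} gives $a^*u=1$, and Lemma \ref{lem:nontrivial} then gives $\beta a=0$. This is a contradiction.
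\end{proof}

\begin{rem}
There are groups of order $\ell^5$ with $B_0\neq0$ for every odd $\ell$ \cite{HKK13}, and there are such groups of order $64$ \cite{CHKK10}. Lemma \ref{lem:algebra} below gives an explicit group of order $\ell^7$ for every $\ell$.
\end{rem}

\section{Calculations}\label{sec:calc}

We now apply Corollary \ref{cor:descent} and Theorem \ref{thm:finite} to projective linear groups and to finite simple groups. In each case we choose an elementary abelian $\ell$-subgroup whose centralizer leads to a finite group with nonzero Bogomolov multiplier.

\subsection{$\PGL_n(\CC)$ and $\PSL_n(\FF_q)$}
As the comparison theorems of \cite{FM84} and \cite{OW20} suggest, the complex group and the finite group can be treated together. The centralizer we use is the structure group of an elementary abelian crossed product algebra. The Bogolomov class on it is modelled on Saltman's examples \cite{Sal87}.

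Write $n=\ell^sm$ with $\ell\nmid m$, and assume $s\geq3$. Let $k$ be a field containing a primitive $\ell^3$-th root of unity $\zeta$. Let $S$ be an elementary abelian group of order $\ell^s$, and index the standard basis of $k^n$ by $S\times\{1,\dots,m\}$. Translation embeds $S$ in $\GL_n(k)$ as a group of permutation matrices. Let $D$ be the group of diagonal matrices. Let $A\subset D$ consist of the matrices whose entry at $(x,i)$ is
\[
\chi(x)\,\epsilon_i,\qquad\text{for some }\chi\in\Hom(S,\mu_\ell)\text{ and }(\epsilon_1,\dots,\epsilon_m)\in\mu_\ell^m.
\]
This is an elementary abelian $\ell$-group. Since $s\geq2$, both $S$ and $A$ lie in $\SL_n(k)$.

\begin{lem}\label{lem:cent}
The centralizer of the image of $A$ in $\PGL_n(k)$ is $(D\rtimes S)/k^\times$.
\end{lem}

\begin{proof}
Elements of $D\rtimes S$ commute with $A$ up to scalars. Conversely, suppose that $waw^{-1}=c(a)a$ for all $a\in A$, with $c(a)\in k^\times$. Then $c$ is a character of $A$. The character group of $A$ is $S\times(\ZZ/\ell)^m$, and the basis vector $(x,i)$ has weight $(x,e_i)$. These weights are distinct, and $w$ permutes the weight lines through translation by $c^{-1}$. The set $\{e_1,\dots,e_m\}$ has cardinality prime to $\ell$, so it is not stable under a nonzero translation. Thus $c\in S$, and $w\in D\rtimes S$.
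\end{proof}

\begin{lem}\label{lem:monomial}
Let $\tilde P$ be a finite subgroup of $D\rtimes S$. Suppose that it contains $S$ and all diagonal matrices of determinant $1$ with entries in $\langle\zeta\rangle$. Let $Z$ be the group of scalars in $\tilde P$. Then $B_0(\tilde P/Z)$ has an element of order $\ell$.
\end{lem}

\begin{proof}
If $[a,b]=z$ is a scalar, then $[a^\ell,b^\ell]=z^{\ell^2}$. The matrices $a^\ell$ and $b^\ell$ are diagonal, so $z^{\ell^2}=1$. By Lemma \ref{lem:criterion}, it remains to show that the scalar $\zeta$ lies in $[\tilde P,\tilde P]$.

For $f=\sum f_xx\in\ZZ[S]$, let $\zeta^f$ be the diagonal matrix with entry $\zeta^{f_x}$ at $(x,i)$. If $f$ lies in the augmentation ideal $I$, then $\zeta^f\in\tilde P$. For $y\in S$ we have $[y,\zeta^f]=\zeta^{(y-1)f}$. So $\zeta^f\in[\tilde P,\tilde P]$ for all $f\in I^2$. Take $f=\sum_{x\in S}(x-1)$. Its class in $I/I^2\cong S$ is the product of all elements of $S$, which is trivial, so $f\in I^2$. Every coefficient of $f$ is congruent to $1$ modulo $\ell^3$. Therefore $\zeta^f$ is the scalar $\zeta$.
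\end{proof}

\begin{thm}\label{thm:pgl}
Suppose that $\ell^3$ divides $n$. Then $\PGL_n(\CC)$ is not K\"unneth at $\ell$. If $q\equiv1\pmod{\ell^3}$, then the finite simple group $\PSL_n(\FF_q)$ is not K\"unneth at $\ell$.
\end{thm}

\begin{proof}
First take $k=\FF_q$. By Lemma \ref{lem:cent}, the centralizer of the image of $A$ in $\PSL_n(\FF_q)$ is the quotient of $(D\rtimes S)\cap\SL_n(\FF_q)$ by its scalars. It is not K\"unneth at $\ell$, by Lemma \ref{lem:monomial} and Theorem \ref{thm:finite}. Corollary \ref{cor:descent}(1) gives the assertion about $\PSL_n(\FF_q)$.

Now take $k=\CC$, and suppose that $\PGL_n(\CC)$ is K\"unneth at $\ell$. Then so is the centralizer $C=(D\rtimes S)/\CC^\times$. For $d\in D$, let $\nu(d)$ be the product of the entries of $d$ at the $\ell^s$ indices $(x,1)$. The character $\nu$ is $S$-invariant, so the formula
\[
dx\longmapsto\nu(d)^{-1}d^{\,\ell^s}x\qquad(d\in D,\ x\in S)
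\]
defines a homomorphism $D\rtimes S\to\GL_n(\CC)$. It is trivial on scalars, and so it is a representation of $C$. The orbit of $[1:\dots:1]\in\PP^{n-1}$ is the complement of the coordinate hyperplanes, which is open. The stabilizer of this point is
\[
P=(\mu_{\ell^s}^n\rtimes S)/\mu_{\ell^s},
\]
the group obtained from $C$ by replacing the torus with its $\ell^s$-torsion. By Corollary \ref{cor:descent}(3), the group $P$ is K\"unneth at $\ell$. This contradicts Lemma \ref{lem:monomial} and Theorem \ref{thm:finite}.
\end{proof}

\subsection{Classical groups in characteristic $\ell$}
Now let $k$ be any finite field of characteristic $\ell$. We use a standard device from the representation theory of algebras: an algebra is the commutant of its right multiplications. We first need an algebra whose units have a Bogomolov class. The construction is a version over $k$ of Bogomolov's examples of nilpotency class two \cite{Bog87}.

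\begin{lem}\label{lem:algebra}
There is an $8$-dimensional associative $k$-algebra $R=k\oplus J$, with $J$ a nilpotent ideal, such that the $\ell$-group $P=1+J$ has $B_0(P)\neq0$.
\end{lem}

\begin{proof}
Let $M=k^4$, with basis $e_1,\dots,e_4$, and write $e_{ij}=e_i\wedge e_j$. Define a product on $\tilde J=M\oplus\Lambda^2M$ by setting $e_ie_j=e_{ij}$ for $i<j$, all other products of basis elements being zero. Triple products vanish, so this is associative. If $x,y\in\tilde J$ have components $v,w\in M$, then
\[
[1+x,1+y]=1+xy-yx=1+v\wedge w.
\]
In particular, the commutator subgroup of $1+\tilde J$ is $1+\Lambda^2M$.

Let $N$ be the span of $e_{12}+e_{34}$, $e_{13}$ and $e_{14}$. The Pl\"ucker quadric takes the value $t^2$ at $t(e_{12}+e_{34})+t'e_{13}+t''e_{14}$. So the decomposable elements of $N$ lie in the span of $e_{13}$ and $e_{14}$. Lemma \ref{lem:criterion} therefore applies to the central subgroup $1+N$ of $1+\tilde J$, and we may take $J=\tilde J/N$.
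\end{proof}

By a finite simple classical group we mean one of the linear, unitary, symplectic or orthogonal simple groups. Such a group is the quotient of a group $\Gamma\subset\SL(V)$ by its scalars. Here $V$ is the natural module, over a finite field $k$. The group $\Gamma$ is either $\SL(V)$ or the commutator subgroup of the isometry group of a nondegenerate form on $V$.

\begin{thm}\label{thm:classical}
Let $G$ be a finite simple classical group in characteristic $\ell$ with natural module $V$. Suppose that $\dim V\geq16$ in the linear case, and that $\dim V\geq50$ in the other cases. Then $G$ is not K\"unneth at $\ell$.
\end{thm}

\begin{proof}
Let $R$ and $P$ be as in Lemma \ref{lem:algebra}. We find an elementary abelian $\ell$-subgroup of $G$ whose centralizer retracts onto $P$. The theorem then follows from Corollary \ref{cor:descent} and Theorem \ref{thm:finite}.

Suppose first that $V$ carries a form. Its Witt index is at least $24$. So $V=W\oplus W'\oplus V_0$, where $W$ and $W'$ are dual totally singular subspaces of dimension $24$ and $V_0$ is the orthogonal complement of their sum. The group $\SL(W)$ acts on $V$ by isometries, through the inverse adjoint on $W'$ and trivially on $V_0$. Being perfect, it lies in $\Gamma$. Identify $W$ with a sum $W_0\oplus W_1\oplus W_2$ of three copies of $R$, and let $W'=W_0'\oplus W_1'\oplus W_2'$ be the dual decomposition.

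For $r,t\in R$, define $a_{r,t}\in\SL(W)$ by
\[
a_{r,t}(w_0,w_1,w_2)=(w_0,\;w_1+w_0r,\;w_2+w_0t).
\]
These elements form an elementary abelian $\ell$-group $A$. Let $P$ act on $W$ by left multiplication on all three summands. It acts by unipotent elements that commute with $A$, so $P\subset C=Z_\Gamma(A)$.

Put $N_{r,t}=a_{r,t}-1\in\operatorname{End}(V)$. The operator $N_{r,0}$ maps $W_0$ to $W_1$, maps $W_1'$ to $W_0'$, and kills the other summands. Both maps are isomorphisms when $r=1$. The same holds for $N_{0,1}$ with the index $1$ replaced by $2$. Hence the subspaces
\begin{align*}
V_1&=\ker N_{1,0}+\ker N_{0,1}=W_1\oplus W_2\oplus W'\oplus V_0,\\
V_2&=\im N_{1,0}=W_1\oplus W_0',\\
V_3&=\im N_{1,0}\cap\im N_{0,1}=W_0'
\end{align*}
are stable under $C$. Each $N_{r,0}$ induces a $C$-equivariant map
\[
n_r\colon R\cong V/V_1\longrightarrow V_2/V_3\cong R,
\]
which is right multiplication by $r$. So the action of $C$ on $V/V_1\cong R$ commutes with all the right multiplications $n_1^{-1}n_r$. It is therefore given by left multiplications, and we obtain a homomorphism
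\begin{equation}\label{eq:retract}
C\longrightarrow R^\times=k^\times\times P\longrightarrow P.
\end{equation}
This is the identity on $P$ and is trivial on scalars.

In the linear case write $V=W_0\oplus W_1\oplus V_0$, and use only the elements $a_{r,0}$. The same argument, with $V_1=\ker N_{1,0}$, $V_2=\im N_{1,0}$ and $V_3=0$, again gives \eqref{eq:retract}.

Finally, a unipotent matrix is not conjugate to a nontrivial scalar multiple of itself. So the centralizer in $G$ of the image of $A$ is the quotient of $C$ by its scalars. By \eqref{eq:retract}, this quotient retracts onto $P$.
\end{proof}

\section{Applications}

We draw two consequences for the properties of classifying spaces studied in \cite{Tot16}.

\subsection{Mixed Tate motives and change of field}
A group $G$ is called \emph{mixed Tate} if the compactly supported motive of $BG$, as defined in \cite{Tot16}, is a mixed Tate motive. We need only one fact about this notion, proved there: if $G$ is mixed Tate, then $\CH^*BG\to\CH^*BG_F$ is surjective for every field extension $F$ of $\CC$. The deductions below from the failure of the K\"unneth formula follow the arguments of that paper.

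\begin{thm}\label{thm:tate}
Let $G$ be a group that is not K\"unneth at $\ell$, for example one of the groups in Theorems \ref{thm:pgl} and \ref{thm:classical}.
\begin{enumerate}
\item There is a finitely generated extension $F$ of $\CC$ such that $\Ch^*BG\to\Ch^*BG_F$ is not surjective.
\item The group $G$ is not mixed Tate.
\item There are an extension $F'$ of $\CC$ and an integer $i$ such that $\Ch^iBG_{F'}$ is infinite. In particular, the ring $\CH^*BG_{F'}$ is not finitely generated.
\end{enumerate}
\end{thm}

\begin{proof}
Suppose that (1) is false, and let $X$ be an approximation to $BG$. Then $\Ch_*X\to\Ch_*X_F$ is surjective for every finitely generated $F$. We claim that $\Ch_*X\otimes\Ch_*Y\to\Ch_*(X\times Y)$ is surjective for every variety $Y$, possibly singular. We may assume that $Y$ is irreducible. A class on $X\times Y$ agrees with some $a\times[Y]$ over the generic point of $Y$. By the localization sequence, the difference comes from $X\times Y'$ for a proper closed subset $Y'\subset Y$. The claim follows by induction on $\dim Y$. Taking $Y=X$ and letting $X$ vary, we get $Q(G,G)=0$. This contradiction proves (1), and (2) follows.

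For (3), choose $\xi\in\Ch^iBG_F$ that is not defined over $\CC$. Let $X$ be an approximation that computes $\Ch^i$. Spread $\xi$ out to a class on $X\times Y$, where $Y$ is a smooth variety with function field $F$. Let $F'$ be the union of the function fields of the powers $Y^N$. Pulling back along the $j$-th projection gives a class $\xi_j\in\Ch^iX_{F'}$ for each $j\geq1$.

Suppose that $\xi_j=\xi_{j'}$ with $j\neq j'$. The equality then holds on $X\times O$, for some $N$ and some dense open subset $O\subset Y^N$. Choose a closed point of $O$, and restrict to the slice through it on which only the $j$-th coordinate varies. At the generic point of this slice $\xi_j$ becomes $\xi$, while $\xi_{j'}$ becomes a class defined over $\CC$. This contradicts the choice of $\xi$. So the classes $\xi_j$ are distinct and $\Ch^iBG_{F'}$ is infinite. Finally, a finitely generated nonnegatively graded ring with degree zero part $\ZZ$ is a finitely generated abelian group in each degree.
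\end{proof}

Thus Totaro's conjecture fails for $\PSL_n(\FF_q)$ for all $q$ and all $n\geq16$. It also fails away from the defining characteristic, for example for $\PSL_8(\FF_9)$ at the prime $2$. Among connected groups, $\PGL_8$ is not mixed Tate, and its Chow ring depends on the base field.

\subsection{Rationality}
The finite groups shown in \cite{Tot16} not to be mixed Tate have nontrivial unramified cohomology, so their quotient varieties $V/G$ are not stably rational. Corollary \ref{cor:descent} separates the two properties, since rationality is not inherited by centralizers.

\begin{example}\label{ex:rational}
Let $P$ be a finite group such that $B_0(P)$ has an element of order $\ell$. Embed $P$ in a symmetric group $\Sigma_N$, and put
\[
\Lambda=\Sigma_N/P,\qquad G=\mu_\ell^\Lambda\rtimes\Sigma_N,\qquad V=\CC^\Lambda\oplus\CC^N.
\]
The group $G$ acts faithfully on $V$, monomially on the first summand and through $\Sigma_N$ on the second. Taking $\ell$-th powers of the coordinates identifies $\CC^\Lambda/\mu_\ell^\Lambda$ with $\CC^\Lambda$, compatibly with $\Sigma_N$. Hence $V/G\cong(\CC^\Lambda\oplus\CC^N)/\Sigma_N$. This is birational to a vector bundle over an open subset of the affine space $\CC^N/\Sigma_N$, so $V/G$ is rational.

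Let $g\in\mu_\ell^\Lambda$ be nontrivial at the coset $P$ and trivial at all other cosets. Then $Z_G(g)=\mu_\ell^\Lambda\rtimes P$, which retracts onto $P$. By Corollary \ref{cor:descent} and Theorem \ref{thm:finite}, the group $G$ is not K\"unneth at $\ell$. In particular, it is not mixed Tate.
\end{example}

\end{document}
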